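\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{mthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathbf M}
\newcommand{\N}{\mathbf N}
\newcommand{\I}{\mathbf I}
\newcommand{\E}{\mathbf E}
\newcommand{\RM}{\mathbf R}
\newcommand{\Leb}{\mathscr L}
\newcommand{\Ha}{\mathscr H}
\newcommand{\e}{\varepsilon}
\newcommand{\rest}{\mathbin{\llcorner}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}

\title[On the decomposition of normal currents]{On the decomposition of normal currents into integral currents}
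\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Morgan's problem of writing a normal $k$-current in $\R^d$ as an integral of integral currents. For all $k$ and $d$ we characterize the currents that have such a representation with integrable mass and boundary mass. We give a pointwise formula for the infima of the two integrals, and show that they can be approached simultaneously. It follows that every normal current in $\R^3$, and every current with $BV$ density in $\R^d$, is an integral of indecomposable integral currents with arbitrarily small loss of mass and of boundary mass. For $d\ge4$ this fails, with any finite loss, already in codimension one and for densities that are H\"older continuous with every exponent less than $1$. As an application we obtain a superposition principle for the transport of divergence-free fields, with no regularity assumption on the velocity.
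\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A $k$-current $T$ in $\R^d$ is \emph{normal} if the masses $\M(T)$ and $\M(\partial T)$ are finite. For $k=1$ this is a vector measure whose divergence is a measure, and for $k=d-1$ it is a vector measure whose curl is a measure. The basic examples are oriented surfaces of finite area and boundary area or, more generally, the elements of the group $\I_k$ of integral currents. Further examples are obtained by averaging: if $\eta$ is a non-negative measure on $\I_k$ with
\begin{equation}\label{e-finite}
\int_{\I_k}\bigl(\M(R)+\M(\partial R)\bigr)\,d\eta(R)<\infty,
\end{equation}
then
\begin{equation}\label{e-dec}
T=\int_{\I_k}R\,d\eta(R)
\end{equation}
is normal. We call such an $\eta$ a \emph{decomposition} of $T$.

Morgan asked in 1984 whether every normal current is a convex integral combination of integral currents \cite[Problem 3.8]{Bro86}. In its strongest form, the question asks for a decomposition with no cancellation, either in the mass or in the boundary mass. The coarea formula provides one for compactly supported cycles of codimension one, and this extends to rectifiable boundaries \cite{HP86,Zwo88}. Bonicatto and Gusev \cite{BG19} proved that every normal $1$-current in the plane has one, consisting of simple curves. For all other $1\le k<d$ the answer is negative. The obstruction is recurrence when $k=1$ \cite{Smi93}, and non-involutivity when $k>1$ \cite{Zwo88,AMas17}. Moreover, Schioppa \cite{Sch16} constructed normal currents of codimension two with purely $2$-unrectifiable support, which have no decomposition at all.

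This leaves two questions: which normal currents have a decomposition, and how much cancellation is unavoidable? We answer both in every dimension and codimension.

Let $G_k$ be the set of simple unit $k$-vectors of $\R^d$. A \emph{tangential field} is a Borel set $A\subset\R^d\times G_k$, with closed and symmetric sections $A(x)$, such that for every $k$-dimensional $C^1$ submanifold $\Sigma$ the orientations of the tangent plane of $\Sigma$ at $x$ belong to $A(x)$ for $\Ha^k$-a.e.\ $x\in\Sigma$. For each finite measure $\mu$ there is a tangential field $A_k(\mu,\cdot)$ which is contained in any other one $\mu$-a.e.\ (Proposition~\ref{p-field}). It consists of the directions in which surfaces can be drawn inside $\mu$, and it may be empty. For $A\subset G_k$ and $v\in\Lambda_k\R^d$ put
\[
|v|_A:=\inf\Bigl\{\sum_i|t_i|\;:\;v=\sum_it_i\xi_i,\ \xi_i\in A\Bigr\}\in[0,\infty],
\]
where the sums are finite. Thus $|\cdot|_{G_k}$ is the mass norm. For a $k$-current $T=\vec T\|T\|$ of finite mass define
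\begin{equation}\label{e-E}
\E(T):=\int_{\R^d}|\vec T(x)|_{A_k(\|T\|,x)}\,d\|T\|(x)\in[\M(T),\infty].
\end{equation}

\begin{mthm}
Let $1\le k\le d$. A normal $k$-current $T$ in $\R^d$ has a decomposition if and only if $\E(T)$ and $\E(\partial T)$ are finite. In this case, for every $\e>0$ it has a decomposition $\eta$, concentrated on indecomposable integral currents, such that
\begin{subequations}\label{e-main}
\begin{align}
\E(T)&\le\int_{\I_k}\M(R)\,d\eta(R)\le(1+\e)\,\E(T),\\
\E(\partial T)&\le\int_{\I_k}\M(\partial R)\,d\eta(R)\le(1+\e)\,\E(\partial T).
\end{align}
\end{subequations}
The two lower bounds hold for every decomposition of $T$.
\end{mthm}

In particular, cycles are decomposed into cycles. The identity \eqref{e-dec} is exact, and $\e$ enters only in the masses. Once this loss is allowed, recurrence and involutivity play no role. The only obstruction left is a pointwise one, and it is checked on $T$ and on $\partial T$ separately.

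We say that $T$ \emph{decomposes with small loss} if for every $\e>0$ it has a decomposition with
\[
\int\M(R)\,d\eta\le(1+\e)\M(T),\qquad\int\M(\partial R)\,d\eta\le(1+\e)\M(\partial T).
\]
Computing \eqref{e-E} gives the following result.

\begin{theorem}\label{t-dim}
For $1\le k\le d$ the following are equivalent:
\begin{enumerate}
\item[(i)] every normal $k$-current in $\R^d$ has a decomposition;
\item[(ii)] every normal $k$-current in $\R^d$ decomposes with small loss;
\item[(iii)] $d\le3$ or $k\in\{1,d\}$.
\end{enumerate}
Moreover, for all $k$ and $d$, a normal current $T$ decomposes with small loss if $T=f\Leb^d$ with $f\in BV$, or if each of $T$ and $\partial T$ is the sum of an absolutely continuous current and a rectifiable current with real multiplicity.
\end{theorem}

For vector measures whose curl is a measure there are therefore three regimes. In $\R^2$ they decompose without loss \cite{BG19}, in $\R^3$ they decompose with small loss, and in $\R^4$ they need not decompose. The next theorem shows that $BV$ cannot be replaced by H\"older continuity, and that $\E$ can be finite and much larger than the mass.

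\begin{theorem}\label{t-counter}
\begin{enumerate}
\item[(i)] Let $3\le k\le d-1$. There is a compactly supported normal $k$-current $T=f\Leb^d$, with $f\in C^{0,\alpha}$ for every $\alpha<1$, such that $\E(\partial T)=\infty$. Neither $T$ nor $\partial T$ has a decomposition.
\item[(ii)] For every $\Lambda>1$ there is a compactly supported normal $2$-cycle $T$ in $\R^6$ with $\Lambda\,\M(T)<\E(T)<\infty$.
\end{enumerate}
\end{theorem}

Two groups of known results are close to ours. The first concerns \emph{rectifiable} pieces, with no control on their boundaries. Normal currents of dimension $1$ or $d-1$ are integrals of such pieces without loss of mass, and so are Zworski's examples; see \cite{Smi93,AMas17,AM23} and the introduction of \cite{Sch16}. The second concerns \emph{approximation}. Normal currents are weak limits of rational polyhedral chains with converging masses \cite{Fed69,Fed74,BRT26}, and $1$-cycles are limits of combinations of closed curves with Morrey bounds \cite{CGHS25}. Approximation alone does not give \eqref{e-dec}, since it applies also to Schioppa's current.

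The proof of the Main Theorem has two independent parts. In Section~\ref{s-field} we show that $\E(T)$ is the least cost of writing $T$ as an integral of rectifiable pieces. The field $A_k(\mu,\cdot)$, and the use of a Rainwater-type lemma to construct it, are modelled on the decomposability bundle of Alberti and Marchese \cite{AM16}; a variant with $k$-rectifiable measures is mentioned in \cite{AM23}.

In Section~\ref{s-close} we remove the spurious boundaries of the pieces. These boundaries cancel only on average, and their total mass may be infinite. After a small modification they fall into finitely many polyhedral types. We then add up many independent pieces, in proportions that make the types almost cancel, and we fill what is left. The error is small with respect to the cost of Section~\ref{s-field}, so the procedure can be iterated.

Theorem~\ref{t-counter} is proved in Section~\ref{s-counter}. The mechanism used there is due to Schioppa \cite{Sch16}: double covers whose slopes are square summable but not summable. We add translations that make the current almost $d$-dimensional, and we let the branching directions vary.

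We do not characterize the currents that decompose with $\e=0$, and we do not determine which closed sets occur as $A_k(\mu,x)$.

\subsection{Application to the transport of divergence-free fields}
Let $\Omega:=(0,1)\times\R^d$ and consider the system
\begin{equation}\label{e-ind}
\partial_tB_j+\sum_{i=1}^d\partial_i(u_iB_j-B_iu_j)=0,\qquad\dive B=0\qquad\text{in }\Omega.
\end{equation}
For $d=3$ this is the induction equation $\partial_tB=\curl(u\times B)$. In general it is the geometric transport equation for $1$-cycles \cite{BDR25}. We say that the finite vector measures $B^0,B^1$ are the initial and final data if
\begin{equation}\label{e-weak}
\int_\Omega\Bigl(B\cdot\partial_ta+\sum_{i,j}(u_iB_j-B_iu_j)\partial_ia_j\Bigr)=\int a(1,\cdot)\cdot dB^1-\int a(0,\cdot)\cdot dB^0
\end{equation}
for all $a\in C_c^\infty(\R^{1+d};\R^d)$. Let $e_0$ be the time direction. Let $\tau$ be the normalization of the simple $2$-vector $(e_0+u)\wedge B$, with $\tau=0$ where $B=0$. A space-time surface is oriented by $\tau$ when its time slices are tangent to $B$ and move with velocity $u$.

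\begin{theorem}\label{t-transport}
Let $B,u$ be Borel fields with $|B|(1+|u|)\in L^1(\Omega)$. Assume that $B$ has bounded support and solves \eqref{e-ind}, with initial and final data that are finite measures. For every $\e>0$ there is a measure $\eta$ on the integral $2$-cycles of $\R^{1+d}$ whose time slices $R_t$ satisfy
\[
B(t,\cdot)\Leb^d=\int R_t\,d\eta(R)\qquad\text{for a.e.\ }t\in(0,1),
\]
and such that
\[
\int\!\!\int_0^1\M(R_t)\,dt\,d\eta\le\|B\|_{L^1(\Omega)}+\e,\qquad
\int\!\!\int_\Omega|\vec R-\tau|^2\,d\|R\|\,d\eta\le\e .
\]
\end{theorem}

Almost every $R_t$ is a countable sum of closed simple curves. Thus every such solution is an exact average of moving systems of loops, which follow $B$ and $u$ up to an arbitrarily small error.

\section{Preliminaries and notation}

\subsection{General notation}
We follow \cite{Fed69} for currents and \cite{AFP00} for $BV$ functions. The closed ball of radius $r$ and center $z$ is $B_r(z)$, and $B_r:=B_r(0)$. We write $\N(T):=\M(T)+\M(\partial T)$. Normal currents need not have compact support. A \emph{rectifiable} current has finite mass and, unless stated otherwise, integer multiplicity. Integral currents have compact support.

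The $k$-currents of finite mass, with the Borel sets of the weak* topology, form a standard Borel space. The set
\[
\I_k(H):=\{R\in\I_k:\ \N(R)\le H,\ \supp R\subset B_H\}
\]
is compact \cite[4.2.17]{Fed69}. An integral current $R$ is \emph{indecomposable} if $\N(R)=\N(R')+\N(R-R')$ with $R'\in\I_k$ forces $R'\in\{0,R\}$.

\subsection{Integral currents and polyhedral chains}
We use four facts from \cite{Fed69}, namely 4.1.24, 4.2.9, 4.2.23 and 4.2.25, in this order.

\begin{theorem}\label{t-fed}
\begin{enumerate}
\item[(a)] Every rectifiable current is a limit in mass of integral currents.
\item[(b)] Given $H,\delta>0$ and $0\le n<d$, there are finitely many integer polyhedral $n$-chains $Z_j$ such that every $D\in\I_n(H)$ can be written as $D=Z_j+\partial P+P'$ for some $j$, with $P,P'$ integral and $\M(P)+\M(P')\le\delta$. All these currents are supported in $B_{H+1}$.
\item[(c)] Let $Z$ be a real polyhedral chain supported in a compact set $K$, and let $U\supset K$ be open. The infimum of $\M(Q)+\M(Z-\partial Q)$ over real polyhedral chains $Q$ supported in $U$ is at most
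\[
\mathbf F_K(Z):=\sup\{Z(\phi):\ \phi\text{ and }d\phi\text{ have comass at most $1$ on }K\}.
\]
\item[(d)] Every $R\in\I_k$ is a countable sum of indecomposable currents $R_i$ with $\N(R)=\sum_i\N(R_i)$.
\end{enumerate}
\end{theorem}

Statement (b) is the deformation theorem on a fine grid, since only finitely many integer chains of the grid have mass and support within given bounds. For $n=0$ one just moves each point to a vertex of the grid.

\subsection{Tools from measure theory}
Let $X,Y$ be standard Borel spaces and let $E\subset X\times Y$ be Borel. If almost every section $E_x$ is non-empty, with respect to a $\sigma$-finite measure on $X$, then there is a Borel map $s$ with $s(x)\in E_x$ a.e.\ \cite[18.1]{Kec95}. We refer to this as \emph{measurable selection}. If all sections are $\sigma$-compact, then the projection of $E$ to $X$ is Borel \cite[18.18]{Kec95}. We also need the following consequence of Rainwater's lemma.

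\begin{theorem}[Glicksberg--K\"onig--Seever, {\cite[Theorem 9.4.4]{Rud80}}]\label{t-gks}
Let $\mathcal K$ be a non-empty, convex, weak* compact set of probability measures on a compact metric space, and let $\mu$ be a finite measure on this space. There are $\lambda\in\mathcal K$ and a Borel set $N$, negligible for every element of $\mathcal K$, such that $\mu\rest N^c\ll\lambda$.
\end{theorem}

\subsection{The rectifiable mass}
\begin{definition}
A \emph{superposition} of a $k$-current $T$ is a non-negative measure $\eta$ on $\I_k$ with $\int\M\,d\eta<\infty$ for which \eqref{e-dec} holds. The \emph{rectifiable mass} $\RM(T)$ is the infimum of $\int\M\,d\eta$ over all superpositions of $T$, with $\inf\emptyset=\infty$.
\end{definition}

Unlike a decomposition, a superposition is subject to no condition on the boundaries. We always discard the atom of $\eta$ at the zero current, so that $\eta$ is $\sigma$-finite. The identity \eqref{e-dec} extends to bounded Borel forms. Clearly $\RM\ge\M$, and $\RM$ is absolutely homogeneous and countably subadditive. On real polyhedral chains $\RM=\M$.

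\begin{lemma}\label{l-rect}
If $T=\int R_s\,d\lambda(s)$ for a Borel family of rectifiable currents with $\int\M(R_s)\,d\lambda<\infty$, then $\RM(T)\le\int\M(R_s)\,d\lambda$.
\end{lemma}

\begin{proof}
By Theorem~\ref{t-fed}(a), each $R_s$ is a sum $\sum_jR_{s,j}$ of integral currents with $\sum_j\M(R_{s,j})\le(1+\e)\M(R_s)$. By measurable selection the maps $s\mapsto R_{s,j}$ can be taken Borel. The sum of the images of $\lambda$ under these maps is a superposition of $T$.
\end{proof}

Let $Z$ be a boundary of finite mass, or a cycle of finite mass and positive dimension, supported in $B_H$. The cone $C$ over $Z$ with vertex $0$ satisfies
\begin{equation}\label{e-cone}
\partial C=Z,\qquad\M(C)\le H\,\M(Z),\qquad\RM(C)\le H\,\RM(Z).
\end{equation}
For the last inequality, restrict the pieces of a superposition of $Z$ to $B_H$, take their cones, and apply Lemma~\ref{l-rect}.

\section{Tangential fields and the rectifiable mass}\label{s-field}

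In this section we prove that $\RM=\E$. For $k=0$ the only tangential field is $A(x)=\{\pm1\}$ and $\RM=\E=\M$, so we assume $k\ge1$.

To a Borel family of rectifiable currents with $\int\M(R_s)\,d\lambda<\infty$ we associate the finite measure
\begin{equation}\label{e-V}
V:=\int(\mathrm{id},\vec R_s)_\#\|R_s\|\,d\lambda(s)\qquad\text{on }\R^d\times G_k.
\end{equation}
We disintegrate it as $V=\nu\otimes V_x$, where the $V_x$ are probability measures on $G_k$. A rectifiable set is covered, up to a null set, by countably many $C^1$ submanifolds. Hence $V$ is concentrated on every tangential field $A$, that is,
\begin{equation}\label{e-supp}
\supp V_x\subset A(x)\qquad\text{for $\nu$-a.e.\ }x.
\end{equation}

\begin{proposition}\label{p-field}
Let $\mu$ be a finite non-negative measure on $\R^d$. There are a tangential field $A=A_k(\mu,\cdot)$ and a measure $V$ of the form \eqref{e-V} such that, with $X:=\{x:A(x)\ne\emptyset\}$,
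\[
\mu\rest X\ll\nu,\qquad A(x)=\supp V_x\quad\text{for $\mu$-a.e.\ }x\in X.
\]
In particular, $A(x)\subset A'(x)$ for $\mu$-a.e.\ $x$, for every tangential field $A'$.
\end{proposition}

\begin{proof}
Consider the countably many pairs $c=(P,n)$, where $n\ge1$ is an integer and $P$ belongs to a fixed countable dense set of $k$-planes. Let $O_n$ be the interior of $B_n$. Let $\mathcal G_c$ be the compact set of $1/n$-Lipschitz maps $g\colon P\cap B_n\to P^\perp\cap B_n$. Let $U_c\subset G_k$ be the open set of orientations of graphs of linear maps $P\to P^\perp$ of norm less than $1/n$.

For $g\in\mathcal G_c$, let $m_g$ be the image of the normalized Lebesgue measure of $P\cap B_n$ under $y\mapsto y+g(y)$. It depends continuously on $g$, and it is equivalent to $\Ha^k$ on the graph of $g$. We apply Theorem~\ref{t-gks} to $\mu\rest O_n$ and to the set of all averages of the measures $m_g$. This gives a probability $\lambda_c$ on $\mathcal G_c$ and a Borel set $N_c\subset O_n$ such that
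\begin{equation}\label{e-Nc}
m_g(N_c)=0\quad\text{for all }g\in\mathcal G_c,\qquad\mu\rest(O_n\setminus N_c)\ll\int m_g\,d\lambda_c(g).
\end{equation}
Define
\[
A:=(\R^d\times G_k)\setminus\bigcup_c(N_c\times U_c).
\]

\emph{Step 1. The field $A$ is tangential.} Its sections are closed and symmetric. Suppose that a $C^1$ submanifold $\Sigma$ has its orientations in $U_c$ at a point $x\in O_n$. By Kirszbraun's theorem, followed by the projection onto $P^\perp\cap B_n$, a neighborhood of $x$ in $\Sigma$ lies in the graph of some $g\in\mathcal G_c$. By \eqref{e-Nc} this neighborhood meets $N_c$ in an $\Ha^k$-null set.

\emph{Step 2. Construction of $V$.} Take the graphs of the maps $g\in\mathcal G_c$ with both orientations, distributed according to $\lambda_c$. Sum over $c$ with positive weights that make the total mass finite, and let $V$ be the associated measure \eqref{e-V}. The measures $V_x$ can be taken symmetric. The graphs in $\mathcal G_c$ are oriented by elements of $\overline U_c$, so \eqref{e-Nc} gives
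\[
\mu\rest(O_n\setminus N_c)\ll V_x(\overline U_c)\,\nu .
\]
Hence, outside a $\mu$-null set, $x\in O_n\setminus N_c$ implies $V_x(\overline U_c)>0$.

Let $\xi\in A(x)$. For every $n>|x|$ there is $c=(P,n)$ with $\xi\in U_c$, and then $x\in O_n\setminus N_c$. This proves that $\mu\rest X\ll\nu$. Since these sets $\overline U_c$ shrink to $\{\pm\xi\}$ as $n\to\infty$, it also proves that $A(x)\subset\supp V_x$ for $\mu$-a.e.\ $x\in X$. The opposite inclusion and the minimality of $A$ follow from \eqref{e-supp}.
\end{proof}

\begin{proposition}\label{p-formula}
For every current $T$ of finite mass, $\RM(T)=\E(T)$.
\end{proposition}

\begin{proof}
Put $\mu:=\|T\|$ and $A:=A_k(\mu,\cdot)$. The function $(x,v)\mapsto|v|_{A(x)}$ is Borel: by Carath\'eodory's theorem its sublevel sets are projections of Borel sets with compact sections.

\emph{Lower bound.} Let $\eta$ be a superposition of $T$ and let $V$ be the associated measure \eqref{e-V}. Then $T=b\,\nu$ with $b(x):=\int\xi\,dV_x(\xi)$. By \eqref{e-supp} we have $|b(x)|_{A(x)}\le1$ for $\nu$-a.e.\ $x$. By homogeneity,
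\[
\E(T)=\int|b(x)|_{A(x)}\,d\nu(x)\le\nu(\R^d)=\int\M\,d\eta .
\]

\emph{Upper bound.} Assume $\E(T)<\infty$, and let $V$ now be given by Proposition~\ref{p-field}. For $\mu$-a.e.\ $x$ the vector $\vec T(x)$ lies in the span of $A(x)$. In particular $A(x)\ne\emptyset$, so $\mu\ll\nu$.

Let $(W_i)$ be a countable base of $G_k$. Let $b_i(x)$ be the mean of $\xi$ over $W_i$ with respect to $V_x$, where we only use the indices $i$ with $V_x(W_i)>0$. Since $A(x)=\supp V_x$, the vectors $b_i(x)$ lie in the convex hull of $A(x)$, and every point of $A(x)$ is a limit of such vectors. Their absolutely convex hull is therefore dense in the unit ball of the finite-dimensional normed space $(\operatorname{span}A(x),|\cdot|_{A(x)})$, so it contains the open unit ball. By measurable selection there are Borel functions $t_i$ such that, $\mu$-a.e.,
\[
\vec T(x)=\sum_it_i(x)b_i(x),\qquad\sum_i|t_i(x)|\le(1+\e)|\vec T(x)|_{A(x)} .
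\]
Set
\[
a(x,\xi):=\frac{d\mu}{d\nu}(x)\sum_i\frac{t_i(x)}{V_x(W_i)}\mathbf 1_{W_i}(\xi),\qquad a_s(x):=a(x,\vec R_s(x)).
\]
Then $\int|a|\,dV\le(1+\e)\E(T)$ and
\[
T=\int a_sR_s\,d\lambda(s)=\int\!\!\int_0^\infty\bigl(R_s\rest\{a_s>r\}-R_s\rest\{a_s<-r\}\bigr)\,dr\,d\lambda(s).
\]
Lemma~\ref{l-rect} gives $\RM(T)\le\int|a|\,dV$, and $\e$ is arbitrary.
\end{proof}

\section{From superpositions to decompositions}\label{s-close}

We first record a weighted form of Theorem~\ref{t-fed}(c).

\begin{lemma}\label{l-fill}
Let $Z$ be a real polyhedral $(k-1)$-chain supported in $B_{H+1}$. Suppose that $Z=\partial S+S'$, where $S$ and $S'$ have finite mass. For all $L,\delta>0$ there is a polyhedral $k$-chain $Q$ with rational coefficients, supported in $B_{H+3}$, such that
\[
\M(Q)+L\,\M(Z-\partial Q)\le\M(S)+L\,\M(S')+\delta .
\]
\end{lemma}

\begin{proof}
After a dilation by the factor $1/L$ we may assume $L=1$; the three radii change, but only their order matters. Let $K$ be the intermediate ball $B_{H+2}$, and let $p\colon\R^d\to K$ be a smooth $1$-Lipschitz map which is the identity near $B_{H+1}$.

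If $\phi$ and $d\phi$ have comass at most $1$ on $K$, then $p^*\phi$ and $dp^*\phi$ have comass at most $1$ everywhere. By a cutoff argument, the identity $Z=\partial S+S'$ can be tested with $p^*\phi$. Hence $\mathbf F_K(Z)\le\M(S)+\M(S')$. Now apply Theorem~\ref{t-fed}(c) and approximate the coefficients of $Q$ by rational numbers.
\end{proof}

The next lemma is the main step.

\begin{lemma}\label{l-step}
Let $T$ be a normal $k$-current with $\RM(T)+\RM(\partial T)<\infty$, and let $\delta>0$. There is a measure $\eta$ on $\I_k$ such that, with $T_0:=\int R\,d\eta$,
\begin{align*}
\int\M(R)\,d\eta&\le\RM(T)+20\delta,&\RM(T-T_0)&\le20\delta,\\
\int\M(\partial R)\,d\eta&\le\RM(\partial T)+20\delta,&\RM(\partial T-\partial T_0)&\le20\delta .
\end{align*}
If $\partial T=0$, then $\eta$ can be taken concentrated on cycles.
\end{lemma}

\begin{proof}
\emph{Step 1. Reduction to a compact family.} Choose superpositions $\alpha$ of $T$ and $\beta$ of $\partial T$ which are optimal up to $\delta$, with $\beta=0$ if $\partial T=0$. Let $\alpha'$ and $\beta'$ be their restrictions to the currents of mass at least $1/H$ in $\I_k(H)$ and in $\I_{k-1}(H)$. These are finite measures. Fix $H$ so large that the restriction decreases each of $\int\M\,d\alpha$ and $\int\M\,d\beta$ by at most $\delta$. Put $L:=1$ if $\partial T\ne0$, and $L:=H+3$ if $\partial T=0$.

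We work with pairs $(I,J)\in\I_k\times\I_{k-1}$ and call $\partial I-J$ the \emph{defect} of the pair. A finite measure $\kappa$ on pairs \emph{has error at most} $e$ if
\begin{align*}
\int\M(I)\,d\kappa&\le\RM(T)+e,&\RM\Bigl(T-\int I\,d\kappa\Bigr)&\le e,\\
\int\M(J)\,d\kappa&\le\RM(\partial T)+\frac eL,&\RM\Bigl(\partial T-\int J\,d\kappa\Bigr)&\le\frac eL .
\end{align*}
Let $\kappa_0$ be the sum of the images of $\alpha'$ under $I\mapsto(I,0)$ and of $\beta'$ under $J\mapsto(0,J)$. It has error at most $\delta$, and its defects lie in $\I_{k-1}(H)$. Our aim is to make all defects vanish while keeping the error small.

\emph{Step 2. Finitely many defects.} By Theorem~\ref{t-fed}(b) and measurable selection, write each defect as $Z_j+\partial P+P'$. Replace $(I,J)$ by $(I-P,J+P')$, whose defect is $Z_j$. Since $\kappa_0$ is finite and $\M(P)+\M(P')$ can be made uniformly small, we may assume that the image of $\kappa_0$ has error at most $2\delta$.

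This image is a finite sum $\sum_jt_j\kappa_j$, where $t_j>0$ and $\kappa_j$ is a probability on pairs with defect $Z_j$. Changing the $t_j$ slightly, we obtain a measure $\kappa=\sum_jt_j\kappa_j$ with rational $t_j>0$ and error at most $3\delta$.

\emph{Step 3. Filling the mean defect.} The rational polyhedral chain $Z:=\sum_jt_jZ_j$ satisfies
\[
Z=\partial\Bigl(\int I\,d\kappa-T\Bigr)+\Bigl(\partial T-\int J\,d\kappa\Bigr).
\]
Lemma~\ref{l-fill} gives a rational polyhedral chain $Q$ in $B_{H+3}$ with
\[
\M(Q)+L\,\M(Z-\partial Q)\le7\delta .
\]

\emph{Step 4. Adding independent pieces.} Choose an integer $q\ge1$ such that all $qt_j$ and all coefficients of $qQ$ are integers. For each $j$, sample $qt_j$ independent pairs $(I_{j,l},J_{j,l})$ with law $\kappa_j$. Define the random integral current
\[
R:=\sum_{j,l}I_{j,l}-qQ.
\]
The defects of the sampled pairs add up to $qZ$, whatever the outcome. Therefore
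\[
\partial R=\sum_{j,l}J_{j,l}+q(Z-\partial Q).
\]
Let $\eta$ be the law of $R$ divided by $q$. Then
\[
\int R\,d\eta=\int I\,d\kappa-Q,\qquad\int\partial R\,d\eta=\int J\,d\kappa+(Z-\partial Q).
\]
By the triangle inequality, and since $\RM=\M$ on polyhedral chains, the image of $\eta$ under $R\mapsto(R,\partial R)$ has error at most $10\delta$. This proves the lemma when $\partial T\ne0$.

If $\partial T=0$, we have $\int\M(\partial R)\,d\eta\le10\delta/L$, and every $R$ is supported in $B_L$. Subtract from $R$ the cone over $\partial R$. The result is an integral cycle, and by \eqref{e-cone} the integral of the masses of the cones is at most $10\delta$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
A decomposition $\eta$ of $T$ is a superposition of $T$, and its image under $\partial$ is a superposition of $\partial T$. So the lower bounds in \eqref{e-main} and the necessity of the condition follow from Proposition~\ref{p-formula}.

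Conversely, let $\E(T)$ and $\E(\partial T)$ be finite and fix $\delta>0$. Put $T_1:=T$. Given $T_j$, let $\eta_j$ be the measure provided by Lemma~\ref{l-step} for $T_j$, with $2^{-j}\delta$ in place of $20\delta$, and put
\[
T_{j+1}:=T_j-\int R\,d\eta_j.
\]
Then $T_{j+1}$ is normal, both $\RM(T_{j+1})$ and $\RM(\partial T_{j+1})$ are at most $2^{-j}\delta$, and $T_{j+1}$ is a cycle if $T$ is. In particular $\M(T_j)\to0$. Hence $\eta:=\sum_j\eta_j$ is a decomposition of $T$ with
\[
\int\M(R)\,d\eta\le\E(T)+2\delta,\qquad\int\M(\partial R)\,d\eta\le\E(\partial T)+2\delta.
\]
The second integral vanishes if $\partial T=0$. For $T\neq0$ and small $\delta$ this gives \eqref{e-main}.

It remains to make the pieces indecomposable. For $R\in\I_k(H)$, the currents $R'\in\I_k$ with $\N(R')+\N(R-R')\le\N(R)$ satisfy $\|R'\|\le\|R\|$, and they form a compact subset of $\I_k(H)$. Removing $0$ and $R$ leaves a $\sigma$-compact set. Consequently the indecomposable currents form a Borel set, and the splitting $R=\sum_iR_i$ of Theorem~\ref{t-fed}(d) can be selected measurably. Both the mass and the boundary mass are additive in this splitting. We replace $\eta$ by the sum of its images under the maps $R\mapsto R_i$.
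\end{proof}

\section{Currents that decompose with small loss}

By the Main Theorem, a normal current $T$ decomposes with small loss if and only if $\E(T)=\M(T)$ and $\E(\partial T)=\M(\partial T)$. Since $\E=\RM$ is countably subadditive, the equality $\E=\M$ passes to countable sums of mutually singular currents.

\begin{lemma}\label{l-tangent}
Let $T=v\mu$ be a $k$-current of finite mass and let $k\le n\le d$. Suppose that $\mu\ll\int\Ha^n\rest\Sigma_s\,ds$ for a measurable family of $n$-rectifiable sets $\Sigma_s$. Let $W$ be a Borel field of $n$-planes which is tangent to $\Sigma_s$ at $\Ha^n$-a.e.\ point, for a.e.\ $s$. If $v(x)\in\Lambda_kW(x)$ for $\mu$-a.e.\ $x$, then $\E(T)=\M(T)$.
\end{lemma}

\begin{proof}
Let $A$ be a tangential field and let $\Sigma$ be an $n$-dimensional $C^1$ submanifold. In a chart of $\Sigma$, apply Fubini's theorem to the affine $k$-planes with a given direction, for a countable dense set of directions. Since $A(x)$ is closed, it contains all the simple unit $k$-vectors tangent to $\Sigma$ at $x$, for $\Ha^n$-a.e.\ $x\in\Sigma$. Thus $A(x)\supset G_k\cap\Lambda_kW(x)$ for $\mu$-a.e.\ $x$.

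Any representation of $v(x)$ as a sum of simple vectors can be projected orthogonally to $W(x)$ without increasing its cost. Hence $|v(x)|_{A(x)}=|v(x)|_{G_k}$.
\end{proof}

\begin{proposition}\label{p-cases}
The equality $\E(T)=\M(T)$ holds for a current $T$ of finite mass in each of the following cases:
\begin{enumerate}
\item[(a)] $T$ is absolutely continuous, or rectifiable with real multiplicity;
\item[(b)] $T$ is normal, of dimension $0$, $1$, $d-1$ or $d$;
\item[(c)] $T=\partial(f\Leb^d)$ with $f\in BV$.
\end{enumerate}
\end{proposition}

\begin{proof}
Case (a) is Lemma~\ref{l-tangent} with $n=d$ or $n=k$. By the coarea formula and De Giorgi's theorem \cite[Theorems 3.40 and 3.59]{AFP00}, the lemma also applies with $n=d-1$ when
\begin{equation}\label{e-bv}
\mu\ll|Dg|\quad\text{and}\quad v\in\Lambda_k(\nu_g^\perp)\ \ \mu\text{-a.e.},
\end{equation}
where $g\in BV_{\mathrm{loc}}$ is scalar and $Dg=\nu_g|Dg|$.

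(b) Dimension $0$ is trivial, and normal $d$-currents are absolutely continuous. A normal $1$-current is an integral of rectifiable currents without loss of mass, by Smirnov's theorem \cite{Smi93}; see \cite[Theorem 5.5]{AM16}. So Lemma~\ref{l-rect} applies to it.

The same fact is known in dimension $d-1$ \cite{AMas17,AM23}, and what we need follows directly from \eqref{e-bv}. Identify $T$ with a vector measure $\sigma$ whose curl is a measure. The claim is local, so we may multiply $\sigma$ by a cutoff function. If $\Phi$ is the fundamental solution of the Laplacian, then
\[
\sigma_i=\partial_i\dive(\Phi*\sigma)+\sum_j\partial_j\Phi*(\partial_j\sigma_i-\partial_i\sigma_j).
\]
The last sum is in $L^1_{\mathrm{loc}}$. Hence $g:=\dive(\Phi*\sigma)$ is in $BV_{\mathrm{loc}}$, and the singular part of $\sigma$ is $D^sg$. Thus the singular part of $T$ satisfies \eqref{e-bv}, while the rest is covered by (a).

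(c) By Alberti's rank-one theorem \cite{Alb93}, $D^sf=(a\otimes\nu)|D^sf|$. The singular part of $T$ is then $-\iota_\nu a\,|D^sf|$, where $\iota_\nu$ is the contraction with $\nu$, and $\iota_\nu a\in\Lambda_k(\nu^\perp)$. Partition $\R^d$, up to a $|D^sf|$-null set, into Borel sets on each of which some component of $a$ does not vanish. On each of these sets \eqref{e-bv} holds, with $g$ the corresponding component of $f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-dim}]
If (iii) holds, then $k$ and $k-1$ belong to $\{0,1,d-1,d\}$, so (ii) follows from Proposition~\ref{p-cases}(b). Clearly (ii) implies (i). If (iii) fails, then $d\ge4$ and $2\le k\le d-1$. In this case Theorem~\ref{t-counter}(i), proved below, shows that (i) fails; for $k=2$ one takes the boundary of the $3$-dimensional example. The last assertion follows from Proposition~\ref{p-cases}(a) and (c).
\end{proof}

\section{Branched graphs and the failure of decomposition}\label{s-counter}

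\subsection{The construction}
Write $\R^d=\R^m\times\C$ with $m\ge2$. Let $(\pi_j)_{j\ge1}$ be a periodic sequence of surjective linear maps $\R^m\to\R^2$ of norm at most $1$. Put
\[
h(y):=\sin(2\pi y_1)+i\sin(2\pi y_2),\qquad y\in\R^2,
\]
and let $\phi$ be a Borel function with $\phi^2=h|h|$. Away from the zeros of $h$, the two-valued function $\pm\phi$ has smooth local branches with uniformly bounded derivatives. We denote by $D\phi(y)$ the derivative of the branch through $\phi(y)$.

Fix a small $\theta\in(0,1/8)$ and then a large integer $M$. Set
\[
r_j:=2^{-M4^j},\qquad a_j:=r_j/j,\qquad\theta_j:=2^{-j}\theta,\qquad b_j:=\theta_ja_j .
\]
We choose $M$ so that $a_{j+1}\le b_j/10$ for all $j$. Define the finite subsets of $\C=\R^2$
\[
\Gamma_1:=\{0\},\qquad\Gamma_{j+1}:=10a_{j+1}\Z^2\cap[0,b_j]^2 .
\]
Let $t_j\in\Gamma_j$ and $\sigma_j\in\{\pm1\}$ be independent and uniformly distributed. For $x\in\R^m$ put
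\[
v_j(x):=t_j+\sigma_ja_j\phi(\pi_jx/r_j),\qquad u_j:=\sum_{l\le j}v_l,\qquad u:=\sum_{l\ge1}v_l .
\]
Since $|\phi|\le\sqrt2$, we have $|u|\le2$ and
\begin{equation}\label{e-tail}
\sum_{l>j}\bigl(|t_l|+\sqrt2\,a_l\bigr)\le2b_j .
\end{equation}
Put $Dv_j(x):=j^{-1}\sigma_jD\phi(\pi_jx/r_j)\pi_j$. By Khintchine's inequality, the series $Du(x):=\sum_jDv_j(x)$ converges in $L^p$ of the probability space for every $p<\infty$, uniformly in a.e.\ $x$. Its $L^p$ norm is bounded in terms of $p$ and $m$ only.

For $1\le n\le m$ and $\xi\in\Lambda_n\R^m$, define an $n$-current of locally finite mass by
\begin{equation}\label{e-S}
S_\xi(\omega):=\int_{\R^m}\mathbb E\,\bigl\langle\omega(x,u(x)),\Lambda_n(\mathrm{id},Du(x))\,\xi\bigr\rangle\,dx .
\end{equation}
Here $\mathbb E$ is the expectation. The current $S_\xi$ does not depend on the choice of $\phi$.

\begin{lemma}\label{l-S}
We have $\partial S_\xi=0$. For every $\gamma>0$ there is $C$ such that $\|S_\xi\|(B_\rho(z))\le C\rho^{d-\gamma}$ for all $z\in\R^d$ and $\rho\le1$.
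\end{lemma}

\begin{proof}
Let $S^j_\xi$ be defined by \eqref{e-S} with $u_j$ in place of $u$, so that $S_\xi^j\to S_\xi$. The branch set $Y\subset\R^m$ of $u_j$ is a locally finite union of affine subspaces of codimension two. Away from $Y\times\C$, the current $S_\xi^j$ is locally a finite average of images of the cycle $\xi\Leb^m$ under smooth graph maps. Hence it has no boundary there. Since $Du_j$ is bounded, the mass of $S^j_\xi$ within distance $\rho$ of $Y\times\C$ is locally $O(\rho^2)$. Cutoff functions with gradient $O(1/\rho)$ now show that $\partial S_\xi^j=0$. Thus $\partial S_\xi=0$.

For the growth bound we use H\"older's inequality in \eqref{e-S} and condition on the signs. It is then enough to prove that $t:=\sum_lt_l$ satisfies
\[
\mathbb P(|t-w|\le\rho)\le C_\gamma\rho^{2-\gamma}\qquad\text{for all }w\in\C,\ \gamma>0,\ \rho<b_1 .
\]
Let $b_{j+1}\le\rho<b_j$. By \eqref{e-tail}, different values of $(t_1,\dots,t_j)$ have sums at distance at least $9a_j>6b_j$. So the event $|t-w|\le\rho$ determines $t_1,\dots,t_j$. It also confines $t_{j+1}$ to a disc of radius $3\rho$, which leaves at most $(2\rho/b_{j+1})^2$ values. Since $\#\Gamma_{l+1}\ge(b_l/10a_{l+1})^2$, the probability of the event is at most
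\[
\frac{4\rho^2}{b_{j+1}^2}\prod_{l=1}^j\Bigl(\frac{10a_{l+1}}{b_l}\Bigr)^2=\frac{4\rho^2}{b_1^2}\prod_{l=1}^j\Bigl(\frac{10}{\theta_{l+1}}\Bigr)^2\le C^{j^2}\rho^2 .
\]
As $\rho<2^{-4^j}$, this is at most $C_\gamma\rho^{2-\gamma}$.
\end{proof}

Let $F_j(x)$ and $F(x)$ be the sets of possible values of $u_j(x)$ and $u(x)$. The map $F_j$ is Lipschitz for the Hausdorff distance, with constant $C(1+\log j)$, and $F(x)$ is within Hausdorff distance $2b_j$ of $F_j(x)$. Define the compact sets
\begin{align*}
K_0&:=\{x\in[0,1]^m:\ |h(\pi_jx/r_j)|\ge5\theta_j\text{ for all }j\},\\
K&:=\{(x,w):\ x\in K_0,\ w\in F(x)\}.
\end{align*}
The zeros of $h$ are non-degenerate, so the $j$-th condition removes a set of measure at most $C\theta_j^2$, where $C$ depends only on the maps $\pi_j$. We fix $\theta$ so that $\Leb^m(K_0)\ge1/2$. For a constant $n$-form $\alpha$ on $\R^m$, viewed as a form on $\R^d$, formula \eqref{e-S} gives
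\begin{equation}\label{e-K}
S_\xi(\mathbf 1_K\alpha)=\langle\alpha,\xi\rangle\,\Leb^m(K_0).
\end{equation}

\begin{lemma}\label{l-holes}
Let $\Sigma\subset\R^d$ be $n$-rectifiable, with $2\le n\le d$. For every $i$, the form $\pi_i^*(dy_1\wedge dy_2)$ vanishes on the tangent plane of $\Sigma$ at $\Ha^n$-a.e.\ point of $\Sigma\cap K$.
\end{lemma}

\begin{proof}
We may assume that $\Sigma$ is a $C^1$ submanifold. Where the form does not vanish, $y=\pi_ix$ can be completed to local coordinates on $\Sigma$. By Fubini's theorem it is enough to prove the following claim: if $D\subset\R^2$ is a dyadic square and $(X,g)\colon D\to\R^m\times\C$ is $L$-Lipschitz with $\pi_iX(y)=y$, then $E:=(X,g)^{-1}(K)$ is negligible.

Let $j$ be large and such that $\pi_j=\pi_i$. Let $Q\subset D$ be a square of the grid $r_j\Z^2$ whose interior meets $E$, and let $c$ be its center. Consider the annulus $r_j/8\le|y-c|\le r_j/4$.

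\emph{Step 1. The sheets are separated over the annulus.} For $l<j$ and $y\in Q$, since $Q$ meets $E$ and $j$ is large,
\[
|h(\pi_lX(y)/r_l)|\ge5\theta_l-CLr_j/r_l\ge4\theta_l .
\]
Moreover $|h(y/r_j)|\ge1/2$ on the annulus. Take two different values of $(t_l,\sigma_l)_{l\le j}$, and let $l$ be the first index at which they differ. The two values of $v_l(X(y))$ are at distance at least $8b_l$ if $l<j$, and at least $a_j$ if $l=j$. By \eqref{e-tail}, the two values of $u_j(X(y))$ are at distance at least $a_j$.

\emph{Step 2. Every circle contains a hole.} Put
\[
\chi(y):=\dist\bigl(g(y),F_j(X(y))\bigr).
\]
Suppose that $\chi<a_j/2$ on one of the circles $|y-c|=s$ of the annulus. By Step 1, the point of $F_j(X(y))$ nearest to $g(y)$ is unique, determines $t_j$ and $v_j$, and locally follows one continuous sheet. Then $(v_j-t_j)/a_j$ is a continuous square root of $(h|h|)(y/r_j)$ on the circle. This is impossible, because $h(y/r_j)$ has winding number $1$ there. Hence each of these circles contains a point where $\chi\ge a_j/2$.

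On $E$ we have $\chi\le2b_j\le a_j/4$, and $\chi$ is Lipschitz with constant $L_j:=CL(1+\log j)$. Put $\rho_j:=a_j/(8L_j)$. Each circle then contains an arc of length $\rho_j$ at distance at least $\rho_j$ from $E$. Therefore
\[
\Leb^2\bigl(\{y\in Q:\dist(y,E)\ge\rho_j\}\bigr)\ge\frac{\rho_jr_j}8=\frac{\Leb^2(Q)}{64jL_j}.
\]

\emph{Step 3. Conclusion.} For large $j$, let $E_j$ be the union of the squares of the grid $r_j\Z^2$ whose interior meets $E$. These sets decrease and contain $E$ up to a null set. Since $\sqrt2\,r_{j+1}<\rho_j$ for large $j$, Step 2 gives
\[
\Leb^2(E_{j+1})\le\Bigl(1-\frac1{64jL_j}\Bigr)\Leb^2(E_j)
\]
for all large $j$ in an arithmetic progression. The series $\sum1/(j\log j)$ diverges along this progression, so $\Leb^2(E)=0$.
\end{proof}

Taking $n=d$ we see that $\Leb^d(K)=0$.

\subsection{Proof of Theorem~\ref{t-counter}}
Fix a non-negative $\psi\in C_c^\infty(\R^d)$ equal to $1$ on $[0,1]^m\times\{|w|\le2\}$, and hence on $K$.

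\begin{proof}[Proof of (i)]
Let $m=d-2$ and $n=k-1$, so that $2\le n\le m$. Take $\pi_jx=(x_1,x_2)$ for all $j$, and put
\[
Z:=\psi S_{e_1\wedge\dots\wedge e_n},\qquad\omega:=\mathbf 1_K\,dx_1\wedge\dots\wedge dx_n .
\]
By \eqref{e-K} we have $Z(\omega)\ge1/2$. By Lemma~\ref{l-holes} we have $R(\omega)=0$ for every rectifiable $n$-current $R$.

View currents as distributions with values in multivectors. Then $\partial=-\sum_i\iota_{e_i}\partial_i$. The operator $\partial^*:=-\sum_ie_i\wedge\partial_i$ satisfies $\partial\partial^*+\partial^*\partial=\Delta$. With $\Phi$ the fundamental solution of the Laplacian, this gives
\[
Z=\partial\partial^*(\Phi*Z)+\partial^*(\Phi*\partial Z).
\]
By Lemma~\ref{l-S}, both $Z$ and $\partial Z$ are compactly supported measures with growth $\rho^{d-\gamma}$, for every $\gamma\in(0,1)$. The convolution of such a measure with $\nabla\Phi$ belongs to $C^{0,1-\gamma}$. Indeed, to compare its values at two points at distance $\rho$, sum over dyadic annuli, using $|\nabla\Phi(z)|\le C|z|^{1-d}$ for radii below $2\rho$ and $|\nabla^2\Phi(z)|\le C|z|^{-d}$ for larger radii.

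Thus $T:=\psi\,\partial^*(\Phi*Z)$ has a density in $C^{0,\alpha}$ for all $\alpha<1$, and $\partial T-\psi Z$ has a continuous, compactly supported density. So $T$ is normal. Since $\Leb^d(K)=0$, we get $\partial T(\omega)=Z(\omega)>0$. Hence $\partial T$ has no superposition, and $\E(\partial T)=\infty$ by Proposition~\ref{p-formula}.
\end{proof}

\begin{proof}[Proof of (ii)]
Let $m=4$. Choose complementary planes $P_1,P_2\subset\R^4$ with unit orientations $\xi_1,\xi_2$ such that $\lambda:=|\xi_1-\xi_2|$ is small. Choose linear coordinates $y$ with $P_1=\{y_3=y_4=0\}$ and $P_2=\{y_1=y_2=0\}$. Let $\pi_j$ run periodically through the four maps $(y_a,y_b)$ with $a\in\{1,2\}$ and $b\in\{3,4\}$, the coordinates being scaled so that these maps have norm at most $1$. Put $T':=\psi S_{\xi_1-\xi_2}$. Then $\N(T')\le C\lambda$, with $C$ independent of $\lambda$.

We claim that $\RM(T')\ge1$. Let $R$ be a rectifiable $2$-current. By Lemma~\ref{l-holes}, at $\|R\|$-a.e.\ point of $K$ the projection of $\vec R$ to $\Lambda_2\R^4$ has the form $s_1\xi_1+s_2\xi_2$. This projection is simple and has norm at most $1$, so $s_1s_2=0$ and $|s_1|+|s_2|\le1$. Choose a constant form $\alpha$ with $\langle\alpha,\xi_1\rangle=1$ and $\langle\alpha,\xi_2\rangle=-1$. Then $|R(\mathbf 1_K\alpha)|\le\M(R)$, whereas $T'(\mathbf 1_K\alpha)\ge1$ by \eqref{e-K}. The claim follows.

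Next we show that $\RM(T')<\infty$. Choose $\phi$ smooth on $\{\operatorname{Im}h\ne0\}$. On almost every affine plane parallel to $P_1$, each function $\operatorname{Im}h(\pi_jx/r_j)$ is a non-zero constant, so all the $v_j$ are smooth there. Almost surely, the restriction of $u$ to such a plane is in $W^{1,2}_{\mathrm{loc}}$, with derivative $Du|_{P_1}$. Its graph over the set of approximate differentiability carries a locally rectifiable current. By Fubini's theorem, \eqref{e-S} expresses $S_{\xi_1}$ as an integral of these currents. Restricting them to the superlevel sets of $\psi$ and using Lemma~\ref{l-rect}, we get $\RM(\psi S_{\xi_1})<\infty$. The same argument, with $\operatorname{Re}h$ in place of $\operatorname{Im}h$, applies to $\xi_2$.

Finally, $\partial T'$ is a normal $1$-cycle. By \eqref{e-cone} and Proposition~\ref{p-cases}(b), its cone has rectifiable mass at most $C\lambda$. Subtracting this cone from $T'$, we obtain a cycle $T$ with
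\[
\M(T)\le C\lambda,\qquad1-C\lambda\le\E(T)<\infty .
\]
It remains to take $\lambda$ small enough.
\end{proof}

\section{A superposition principle for divergence-free fields}

\begin{proof}[Proof of Theorem~\ref{t-transport}]
Let $T:=\bigl((e_0+u)\wedge B\bigr)\Leb^{1+d}\rest\Omega$. For a test form $\omega=\omega_0\,dt+a\cdot dx$ we have
\[
T(d\omega)=\int_\Omega\Bigl(B\cdot(\partial_ta-\nabla\omega_0)+\sum_{i,j}(u_iB_j-B_iu_j)\partial_ia_j\Bigr).
\]
By \eqref{e-weak} and $\dive B=0$, it follows that $\partial T=\delta_1\times B^1-\delta_0\times B^0$. The two terms are compactly supported $1$-cycles. Let $C_0$ and $C_1$ be the cones over $\delta_0\times B^0$ and $\delta_1\times B^1$ with vertices $-e_0$ and $2e_0$. They are supported outside $\Omega$. By \eqref{e-cone} and Proposition~\ref{p-cases}(b), they have finite rectifiable mass.

The current $T+C_0-C_1$ is a cycle, and $\RM(T)=\M(T)$ by Proposition~\ref{p-cases}(a). Given $\delta>0$, the Main Theorem yields a decomposition $\eta$ of this cycle into integral cycles with
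\[
\int\M(R)\,d\eta\le\M(T)+\RM(C_0-C_1)+\delta .
\]
Since $C_0-C_1=\int R\rest\Omega^c\,d\eta$, Lemma~\ref{l-rect} shows that $\int\|R\|(\Omega^c)\,d\eta\ge\RM(C_0-C_1)$. Therefore
\[
T=\int R\rest\Omega\,d\eta,\qquad\int\|R\|(\Omega)\,d\eta\le\M(T)+\delta .
\]
Testing the first identity with the Borel form dual to $\tau$ gives
\[
\int\!\!\int_\Omega\tau\cdot\vec R\,d\|R\|\,d\eta=\M(T).
\]
As $|\vec R-\tau|^2\le2(1-\tau\cdot\vec R)$, we conclude that
\begin{equation}\label{e-tilt}
\int\!\!\int_\Omega|\vec R-\tau|^2\,d\|R\|\,d\eta\le2\delta .
\end{equation}

By slicing theory \cite[4.3]{Fed69}, $R_t$ is an integral $1$-cycle for a.e.\ $t$, and
\[
R(dt\wedge a\cdot dx)=\int R_t\bigl(a(t,\cdot)\bigr)\,dt,\qquad\int_0^1\M(R_t)\,dt=\int_\Omega|\iota_{e_0}\vec R|\,d\|R\| .
\]
Since $T(dt\wedge a\cdot dx)=\int_\Omega B\cdot a$, the first formula gives $B(t,\cdot)\Leb^d=\int R_t\,d\eta$ for a.e.\ $t\in(0,1)$.

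Let $b:=B/|B|$, with $b=0$ where $B=0$. The vector $\iota_{e_0}\tau$ is a non-negative multiple of $b$, so
\[
|\iota_{e_0}\vec R|\le b\cdot\iota_{e_0}\vec R+2|\vec R-\tau| .
\]
We integrate this inequality and use \eqref{e-tilt} and the Cauchy--Schwarz inequality to get
\[
\int\!\!\int_0^1\M(R_t)\,dt\,d\eta\le\|B\|_{L^1(\Omega)}+2\sqrt{2\delta\,(\M(T)+\delta)} .
\]
The theorem follows by taking $\delta$ small.
\end{proof}

\end{document}
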